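\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cT{\mathcal T}
\def\p{\partial}\def\bp{\bar\partial}\def\eps{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Thermalization of the fractional NLS]{Thermalization of the fractional NLS through two Fourier modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple the cubic fractional nonlinear Schr\"odinger equation on the circle, with dispersion $|D_x|^\alpha$, to a heat bath which acts on two Fourier modes only. The other modes are neither forced nor damped. For every $\alpha>1$ we prove that the Gibbs measure is mixing. For $\alpha\geq400$, and with a cutoff on the mass, we prove that it also attracts smooth solutions: for Gaussian data of arbitrarily high regularity, time averages converge to Gibbs averages. Energy thus flows to arbitrarily high frequencies, and the spectrum converges to the Rayleigh--Jeans law. Both results rest on a property of the isolated equation. In a natural class, the Gibbs measure is the only invariant measure for which two neighbouring modes are in thermal equilibrium with the others.
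\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Lebowitz, Rose and Speer \cite{LRS} proposed the Gibbs measure of the nonlinear Schr\"odinger equation as a description of its thermal equilibrium. Following Friedlander \cite{F} and Bourgain \cite{B}, most of the subsequent work has been devoted to building a flow which preserves such a measure. For the fractional NLS on the circle, this was done by Sun and Tzvetkov for $\alpha>\frac65$ in \cite{ST} and for a larger range in \cite{ST2}, and then by Liang and Wang \cite{LW} for all $\alpha>1$. A two dimensional result is proved in \cite{WYZZ}. The long time information which one gets in this way is Poincar\'e recurrence.

Invariance says that equilibrium persists. It does not say that equilibrium is reached. A smooth solution of the isolated equation cannot reach it, since its energy is finite and conserved, while the Gibbs measure lives on functions of infinite energy. Integrability for $\alpha=2$, and the invariant tori of non integrable models \cite{KP,BGR}, are further obstructions. Heat must therefore be supplied, and the question is how little contact with a heat bath is enough. We show that two Fourier modes suffice. The nonlinearity alone then brings the infinitely many other modes to equilibrium.

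\subsection{The fractional nonlinear Schr\"odinger equation}
The equation is
\begin{equation}\label{NLS}
i\p_tu+|D_x|^\alpha u+|u|^2u=0,\qquad (t,x)\in\R\times\T .
\end{equation}
We give $\T$ total measure one, and write $u=\sum u_ne^{inx}$ and $\lambda_n=|n|^\alpha$. The mass and the Hamiltonian
$$
M(u)=\sum_n|u_n|^2,\qquad H(u)=\sum_n\lambda_n|u_n|^2+\frac12\int_\T|u|^4
$$
are conserved. We denote the flow by $\Phi_t$. Its known properties are recalled in Section~\ref{s:prel}.

\subsection{The Gibbs measure and the heat bath}
Let $(g_n)_{n\in\Z}$ be independent standard complex Gaussians, and let $\mu$ be the law of $\sum g_n(1+\lambda_n)^{-1/2}e^{inx}$. We consider two potentials for the mass. The first is $U=0$, and then we set $m=\infty$. The second is the cutoff
\begin{equation}\label{U}
U(M)=\frac1{m-M}\quad(M<m),\qquad U(M)=+\infty\quad(M\geq m),
\end{equation}
with an arbitrary $m>0$. For $\alpha>1$, the Gibbs measure is the probability measure
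$$
d\rho\propto e^{-V}d\mu,\qquad V(u)=\frac12\int_\T|u|^4+U(M(u)).
$$
Formally $d\rho\propto e^{-\cE}du$, where $\cE=H+M+U(M)$. The measure $\rho$ is carried by $H^\sigma$ for $\sigma<\frac{\alpha-1}2$, and it gives no mass to $H^{(\alpha-1)/2}$.

For $u\in L^4(\T)$ with $M(u)<m$, let $K(u,\cdot)$ be the law of the following random function. We keep $u_n$ for $n\neq0,1$, and we draw $(u_0,u_1)\in\C^2$ from the probability density proportional to
$$
\exp\big(-|u_0|^2-2|u_1|^2-V(u)\big).
$$
On $L^2(\rho)$, $K$ is the conditional expectation given $(u_n)_{n\neq0,1}$. The \emph{thermostatted equation} is the Markov process $u(t)$ which solves \eqref{NLS} between the rings of a Poisson clock of rate one, and to which $K$ is applied at each ring. This is a reservoir of the Bergmann--Lebowitz or Andersen type \cite{BL,An}.

\subsection{A characterization of the Gibbs measure}
Our first result is about the isolated equation. The condition $\nu K=\nu$ means that the conditional law of $(u_0,u_1)$, given the other modes, is the Gibbs one.

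\begin{theorem}\label{thm1}
Let $\alpha>2$ and $\sigma>\frac\alpha4$, and let $U$ be either of the two potentials. Let $\nu$ be a probability measure on $H^\sigma\cap\{M<m\}$ which is invariant under $\Phi_t$ and satisfies $\nu K=\nu$. Then $\nu=\rho$.
\end{theorem}

One mode would not be enough. If only $u_k$ is resampled, then $\sum(n-k)|u_n|^2$ is conserved, and conditioning $\rho$ on this quantity gives other invariant measures.

\subsection{Mixing}
The next statement covers the whole range of dispersion of \cite{ST,LW}, as well as the integrable case.

\begin{theorem}\label{thm2}
Let $\alpha>1$ and $U=0$. If the law of $u(0)$ is absolutely continuous with respect to $\rho$, then the solution of the thermostatted equation satisfies, for every Borel set $A$,
$$\lim_{t\to+\infty}\mathbb P(u(t)\in A)=\rho(A).$$
\end{theorem}

\subsection{Thermalization of smooth solutions}
In Theorem~\ref{thm2} the very high frequencies are already thermal at time zero. In our main result they start cold. Set $\jb n=\max(1,|n|)$ and let $\mu_s$ be the law of $\sum g_n\jb n^{-s}e^{inx}$.

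\begin{theorem}\label{thm3}
Let $\alpha\geq400$, $s>\frac{\alpha+1}2$ and $\sigma<\frac\alpha3$, and let $U$ be given by \eqref{U}. Assume that the law of $u(0)$ is absolutely continuous with respect to $\mu_s$ and carried by $\{M<m\}$. Then for every bounded continuous function $f$ on $H^\sigma$, the solution of the thermostatted equation satisfies
$$
\frac1T\int_0^Tf(u(t))\,dt\longrightarrow\int f\,d\rho\qquad\text{in probability, as }T\to+\infty .
$$
\end{theorem}

The exponent $s$ is arbitrarily large, and the initial law may be concentrated near any given smooth function of mass less than $m$. The solution has finite energy at all times, so its law is always singular with respect to $\rho$.

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{thm3}, the following limits hold in probability.
\begin{enumerate}
\item For every $n$, $\frac1T\int_0^T|u_n(t)|^2dt\to\int|u_n|^2d\rho$. This limit is equivalent to $|n|^{-\alpha}$ as $|n|\to\infty$.
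\item For every $A>0$, the proportion of times $t\in[0,T]$ for which $\|u(t)\|_{H^{(\alpha-1)/2}}\leq A$ tends to $0$.
\end{enumerate}
\end{corollary}

The closest earlier results known to us are the following. Lebowitz, Mounaix and Wang \cite{LMW} proved convergence to the Gibbs measure for a frequency truncated NLS with a heat bath. Without truncation, convergence is proved for NLS in \cite{CFL} and for hyperbolic equations in \cite{To}, with noise and damping on all the modes. In the work of Hairer and Mattingly \cite{HM} on the Navier--Stokes equations, the noise acts on finitely many modes but viscosity damps all of them. Baths which are coupled to a few variables only are classical for finite chains of oscillators \cite{EPR}. We know of no earlier convergence result for a nonlinear dispersive equation on a compact domain in which both the noise and the damping have finite rank.

The proof of Theorem~\ref{thm3} has three parts. First we show that the entropy produced up to time $T$ is a small power of $T$. Entropy production is a standard tool for Hamiltonian systems with noise, see \cite{FFL}. Here the entropy relative to $\rho$ is infinite, and we replace it by a comparison with a Gaussian measure which is still cold above a moving frequency. The motion of this front is controlled by a modified energy, in the spirit of \cite{B2,Tz}. Next we prove that no mass escapes to infinite frequency. There is no dissipation at high frequencies, so this is the delicate point. We transport an integration by parts formula along the nonlinear flow in order to isolate two neighbouring high modes, and we use a positivity argument of the same nature as Bogoliubov's inequality. Finally Theorem~\ref{thm1} identifies the limit. Its proof combines the description of Gibbs measures by integration by parts \cite{AmS} with the generation of modes by commutators, which comes from control theory \cite{AS,Sa}.

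\begin{remark}
We do not prove any ergodic property of the isolated flow. Theorem~\ref{thm3} does not reach the weakly dispersive range. The value $400$ is not optimized, but our argument needs both a large $\alpha$ and the bound on the mass. It also says nothing about an individual deterministic initial datum.
\end{remark}

Section~\ref{s:prel} contains the commutator identities and the modified energy. Theorem~\ref{thm1} is proved in Section~\ref{s:rig} and Theorem~\ref{thm2} in Section~\ref{s:mix}. The three parts of the proof of Theorem~\ref{thm3} occupy Sections~\ref{s:ent}, \ref{s:tight} and \ref{s:end}.

\section{Preliminaries}\label{s:prel}
\subsection{The flow and its truncations}
We write $I_n=|u_n|^2$, $\|u\|_\sigma^2=\sum\jb n^{2\sigma}I_n$ and $\nu(f)=\int fd\nu$. Let $\Pi_J$ be the projection on $E_J=\mathrm{span}\{e^{inx}:|n|\leq J\}$, and let $\Phi^J_t$ be the flow on $E_J$ of
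$$\p_tu=i|D_x|^\alpha u+i\Pi_J(|u|^2u).$$
It preserves $M$, $H$ and the Lebesgue measure. Set $\p_n=\p/\p u_n$ and $\bp_n=\p/\p\bar u_n$. The derivative along $\Phi^J_t$ is
$$
L_J=i\sum_{|n|\leq J}\big((\bp_nH)\p_n-(\p_nH)\bp_n\big),
$$
where $H$ is restricted to $E_J$. The derivative along $\Phi_t$ is denoted by $L$. We use two known results.
\begin{itemize}
\item For $\alpha\geq2$, \eqref{NLS} is globally well-posed in $H^\sigma$ for every $\sigma\geq0$, see \cite{FT}.
\item For $\alpha>1$ and $U=0$, \eqref{NLS} has a global flow on a set of full $\rho$ measure, and this flow preserves $\rho$, see \cite{ST,LW}. Its trajectories are continuous in $H^\sigma$ for $\sigma<\frac{\alpha-1}2$, conserve the mass, and solve \eqref{NLS} in the sense of distributions.
\end{itemize}
Let $\alpha\geq2$ and $\sigma>\frac12$. Since $H^\sigma$ is an algebra, Gronwall's lemma shows that $\Phi^J_tu^J\to\Phi_tu$ in $H^\sigma$, locally uniformly in $t$, whenever $u^J\in E_J$ and $u^J\to u$ in $H^\sigma$. The density which defines $K(u,\cdot)$ depends continuously in $L^1(\C^2)$ on $u\in H^\sigma\cap\{M<m\}$, and $K$ preserves $E_J$ for $J\geq1$.

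Condition on the clock and argue by induction on the rings. We find that the law of the thermostatted process depends continuously on the initial datum. We also find that the process obtained by replacing $\Phi_t$ with $\Phi_t^J$ and $u(0)$ with $\Pi_Ju(0)$ converges to it in law, in $H^\sigma$, at every fixed time.

\subsection{Commutator identities}
Vector fields have complex coefficients and are viewed as first order operators. On $E_J$ we set
$$
D_k=u_k\p_{k+1}-\bar u_{k+1}\bp_k,\qquad D=\sum_{k=-J}^{J-1}D_k,\qquad Y=\sum_{k=-J}^{J-1}u_k\bar u_{k+1}.
$$

\begin{lemma}\label{l:comm}
If $a$, $b$, $c$ and $a-b+c$ belong to $[-J,J]$, then
$$[\p_c,[\p_a,[\bp_b,L_J]]]=2i\,\p_{a-b+c}.$$
If $a-b=1$, then $[\p_a,[\bp_b,L_J]]=2iD$. Moreover $DM=0$ and $DH=iL_JY$.
\end{lemma}
\begin{proof}
Treat $u$ and $\bar u$ as independent variables. The linear part of $L_J$ disappears after two commutators with constant fields. The cubic part is the projection of the field $(iu^2\bar u,-i\bar u^2u)$. Its second derivative in the directions $(e^{iax},0)$ and $(0,e^{-ibx})$ is the projection of $2ie^{i(a-b)x}(u,-\bar u)$. This is $2iD$ when $a-b=1$. One more derivative, in the direction $(e^{icx},0)$, gives $2i\p_{a-b+c}$.

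The identity $DM=0$ is immediate. Finally $iD$ is the Hamiltonian field of $Y$, so $iDH=-L_JY$ by antisymmetry of the Poisson bracket.
\end{proof}

For a function $G$, the map $A\mapsto A-(AG)=e^GAe^{-G}$ preserves commutators. For $G=\cE$ we write $A^\dagger=A-(A\cE)$. The function
$$\bp_n\cE=(1+\lambda_n+U'(M))u_n+(|u|^2u)_n$$
makes sense on $L^4\cap\{M<m\}$, even where $\cE$ is infinite. Integration by parts in $(u_0,u_1)$ gives
\begin{equation}\label{ibp}
K(A^\dagger\psi)=0\qquad\text{for }A\in\{\p_0,\bp_0,\p_1,\bp_1\}.
\end{equation}

\subsection{A modified energy}
Let $N\geq1$. We call $a:\R_+\to[1,\infty)$ an \emph{admissible weight} if $a=1$ on $[0,N]$ and, for some $\kappa$,
$$(q/p)^4\leq a(q)/a(p)\leq(q/p)^\kappa\qquad(N\leq p\leq q).$$
We set $Q_a=\sum a(|n|)I_n$ and $\tilde a(p)=a(p)\max(1,p/N)^{-2}$.

\begin{lemma}\label{l:energy}
Let $\alpha\geq6$ and $m<\infty$, and let $a$ be admissible. There is a real quartic form $Z_a$ such that, on $E_J\cap\{M\leq m\}$,
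$$|Z_a|+|L_J(Q_a+Z_a)|\leq CN^{4-\alpha}Q_{\tilde a}.$$
The constant depends only on $\alpha$, $\kappa$ and $m$.
\end{lemma}
\begin{proof}
For $n_1-n_2+n_3-n_4=0$, set $n_*=\max|n_j|$ and
$$\Omega=\lambda_{n_1}-\lambda_{n_2}+\lambda_{n_3}-\lambda_{n_4},\qquad \Omega_a=a(|n_1|)-a(|n_2|)+a(|n_3|)-a(|n_4|).$$
Then $L_JQ_a=-\frac i2\sum\Omega_a\,u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}$. The coefficient $\Omega_a$ vanishes unless $n_*>N$ and $n_2\neq n_1,n_3$.

In that case $|\Omega|\gtrsim n_*^{\alpha-2}$, as in \cite{FT}. Indeed, $|\Omega|$ is the integral of $\alpha(\alpha-1)|n_2+y+y'|^{\alpha-2}$ over a rectangle with sides $n_1-n_2$ and $n_3-n_2$. It suffices to keep a square of side $\frac14$ at a corner which corresponds to the largest frequency.

Set $Z_a=\frac12\sum\Omega^{-1}\Omega_a\,u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}$, the sum being over $\Omega_a\neq0$. Then $L_J(Q_a+Z_a)$ is the sextic form obtained by inserting the nonlinearity in one factor of $Z_a$.

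Consider a monomial of either form, and let $p$ be its largest frequency in absolute value. Then $N<n_*\leq3p$, and the second largest frequency is at least $p/5$. The coefficient is bounded by
$$Ca(n_*)n_*^{2-\alpha}\lesssim a(p)p^{-4}n_*^{6-\alpha}\leq a(p)p^{-4}N^{6-\alpha}.$$
For $p$ in a dyadic block, apply Young's inequality with the two largest frequencies in $\ell^2$ and the others in $\ell^1$. Each $\ell^1$ norm is $O(\sqrt{pm})$, and there are at most four of them. Summing over the blocks, we obtain the bound
$$CN^{6-\alpha}\sum_{|n|\geq N/15}a(|n|)\jb n^{-2}I_n\lesssim N^{4-\alpha}Q_{\tilde a}.\qedhere$$
\end{proof}

\section{Propagation of thermal equilibrium}\label{s:rig}
We treat two settings together. In each of them we define a family $\cF$ of real measures and a class $\cT$ of test functions.

\smallskip\noindent
$\bullet$ \textbf{Setting A.} The assumptions are those of Theorem~\ref{thm1}, and $\cF=\{\nu\}$. The class $\cT$ consists of the functions on $H^\sigma$ which are continuous and bounded, together with each of their first order partial derivatives, and which vanish outside a set $\{\|u\|_\sigma\leq R,\ M\leq m'\}$ with $m'<m$.

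\smallskip\noindent
$\bullet$ \textbf{Setting B.} Here $\alpha>1$, $U=0$ and $\cF=\{g\rho:g\in\cG\}$, where
$$\cG=\{g\in L^2(\rho;\R):K(g\circ\Phi_t)=g\circ\Phi_t\text{ for all }t\in\R\}.$$
The class $\cT$ consists of the functions on $L^6(\T)$ which are continuous and of polynomial growth, together with each of their first order partial derivatives. The space $\cG$ is closed and invariant under the Koopman group, whose generator we also denote by $L$. Hence $\cG\cap D(L)$ is dense in $\cG$, and $L$ maps it into $\cG$.

\smallskip
We say that the mode $n$ is \emph{thermal} if $\nu(\p_n^\dagger\psi)=0$ for all $\nu\in\cF$ and $\psi\in\cT$. By complex conjugation, the same then holds for $\bp_n$. By \eqref{ibp}, the modes $0$ and $1$ are thermal.

\begin{lemma}\label{l:prop}
If $a$, $b$ and $c$ are thermal, then so is $n=a-b+c$.
\end{lemma}
\begin{proof}
Formally this follows from Lemma~\ref{l:comm}. However $L(\bp_b\cE)$ diverges on the support of $\rho$, so we have to truncate.

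By approximating $\psi$ with $\psi\circ\Pi_{N_0}$, cutting off and mollifying, we reduce to test functions $\varphi=\theta\cdot\varphi_0\circ\Pi_{N_0}$ with $\varphi_0\in C_c^\infty(E_{N_0})$. In Setting A, $\theta$ is a smooth compactly supported function of $(M,\|u\|_\sigma^2)\in[0,m)\times[0,\infty)$. In Setting B, $\theta=1$, and we may assume that $\nu=g\rho$ with $g\in D(L)$.

For large $N$, let $L_N$ act on the modes $|k|\leq N$, the other modes being frozen. Set
$$
\cE_N(u)=H(\Pi_Nu)+2M(\Pi_Nu)M(u-\Pi_Nu)+M(u)+U(M(u)),
$$
and $A^\flat=A-(A\cE_N)$. Since $L_N\cE_N=0$, Lemma~\ref{l:comm} gives
\begin{equation}\label{triple}
2i\,\p_n^\flat\varphi=[\p_c^\flat,[\p_a^\flat,[\bp_b^\flat,L_N]]]\varphi .
\end{equation}
For a fixed $k$, the difference $\bp_k^\flat-\bp_k^\dagger$ is the multiplication by
$$
r_{N,k}=\sum_{\substack{n_1-n_2+n_3=k,\ n_2\neq n_1,n_3\\ \max|n_j|>N}}u_{n_1}\bar u_{n_2}u_{n_3}.
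$$
The second term of $\cE_N$ was added in order to remove the paired frequencies from this sum. In each term, the two largest frequencies are comparable. In Setting A, this gives $|r_{N,k}|\lesssim N^{-2\sigma}\|u\|_\sigma^3$. In Setting B, the $L^2(\mu)$ norm of $r_{N,k}$ is $O(N^{\frac12-\alpha})$ by orthogonality. By hypercontractivity, the same holds in $L^p(\rho)$ for every $p<\infty$. In particular $\nu(\p_n^\flat\varphi)\to\nu(\p_n^\dagger\varphi)$. We now show that each of the eight terms on the right of \eqref{triple} has an integral which tends to zero.

\smallskip\noindent
$\bullet$ \textbf{Terms which begin with a constant field.} Seven terms have the form $\pm A^\flat\psi$ with $A\in\{\p_a,\bp_b,\p_c\}$, where $\psi\in\cT$ contains $L_N$ exactly once. Since $\nu(A^\dagger\psi)=0$, we need to estimate the integral of $|r_{N,k}\psi|$ for $k\in\{a,b,c\}$.

By the Leibniz rule, $\psi$ is a finite sum of products. All the factors are bounded uniformly in $N$, on the support of $\theta$ in Setting A and in every $L^p(\rho)$ in Setting B, with at most one exception in each product. The exception arises when the linear part of $L_N$ falls on a derivative of $\int|\Pi_Nu|^4$.

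It is a cubic or quadratic form in $\Pi_Nu$, whose frequencies have a fixed signed sum and whose coefficients are $O(\max\jb{n_j}^\alpha)$. The coefficients of the paired terms are $O(1)$, because $\lambda_{n_1}-\lambda_{n_2}=0$ when $n_1=n_2$. In Setting A this form is $O(1+N^{\alpha-2\sigma})$. In Setting B its $L^p(\rho)$ norm is $O(N^{1/2})$, again by orthogonality and hypercontractivity. Hence
$$
|\nu(A^\flat\psi)|\lesssim
\begin{cases}N^{-2\sigma}+N^{\alpha-4\sigma}&\text{in Setting A},\\ N^{1-\alpha}&\text{in Setting B}.\end{cases}
$$
Both bounds tend to zero.

\smallskip\noindent
$\bullet$ \textbf{The term which begins with $L_N$.} It is $\pm L_N\psi_N$ with $\psi_N=\bp_b^\flat\p_a^\flat\p_c^\flat\varphi$. The function $\psi_N$ depends only on $\Pi_Nu$, on $M$ and, in Setting A, on $\|u\|_\sigma^2$. It is therefore differentiable along the flow, and the linear flow of the modes $|k|>N$ does not change it. Thus $(L-L_N)\psi_N$ is the derivative of $\psi_N$ in the direction
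$$i|u|^2u-i\Pi_N(|\Pi_Nu|^2\Pi_Nu).$$
This direction tends to zero in $H^\sigma$ in Setting A, and in $L^2(\T)$ in Setting B. The derivative of $\psi_N$ on these spaces is bounded uniformly in $N$, by a constant in Setting A and by a polynomial in $\|u\|_{L^6}$ in Setting B. By dominated convergence, $\nu((L-L_N)\psi_N)\to0$.

In Setting A, $\nu(L\psi_N)=0$ by invariance. In Setting B, since $Lg\in\cG$ and $b$ is thermal,
$$\nu(L\psi_N)=-\rho\big((Lg)\,\psi_N\big)=-\rho\big((Lg)\,r_{N,b}\,\p_a^\flat\p_c^\flat\varphi\big)\longrightarrow0.\qedhere$$
\end{proof}

\begin{proposition}\label{p:rig}
In both settings, every $\nu\in\cF$ is a multiple of $\rho$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{l:prop} repeatedly with $\{a,b\}=\{0,1\}$. This shows that all the modes are thermal.

Fix $J$, and disintegrate $\nu$ with respect to $v=u-\Pi_Ju$. We use test functions which are products of a function of $w=\Pi_Ju$ and a function of $v$. For almost every $v$, the conditional measure multiplied by $\exp\big(H(w)-\frac12\int|w|^4+M(w)+V(w+v)\big)$ then has zero gradient, in the sense of distributions, on the connected set $\{w\in E_J:M(w+v)<m\}$. So it is a multiple of the Lebesgue measure there. Consequently, for $f$ bounded and continuous on $L^4(\T)$,
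$$
\nu(f)=\int\frac{\int(fe^{-V})(\Pi_Jw+u-\Pi_Ju)\,d\mu(w)}{\int e^{-V}(\Pi_Jw+u-\Pi_Ju)\,d\mu(w)}\,d\nu(u).
$$
The function $e^{-V}$ is bounded and continuous on $L^4$, and $\Pi_J$ tends strongly to the identity on $L^4$. Hence the quotient tends to $\rho(f)$ as $J\to\infty$. It is bounded by $\sup|f|$, so $\nu(f)=\nu(1)\rho(f)$.
\end{proof}

In Setting A, this is Theorem~\ref{thm1}.

\section{Mixing when $\alpha>1$}\label{s:mix}
\begin{proof}[Proof of Theorem~\ref{thm2}]
We follow the classical argument for weak stability of contractions \cite{Fo}. By approximation in total variation, we may assume that the initial law is $f_0\rho$ with $f_0\in L^2(\rho)$. The law at time $t$ is $f_t\rho$, where
\begin{equation}\label{duh}
f_t=f_0\circ\Phi_{-t}+\int_0^t\big((K-1)f_r\big)\circ\Phi_{r-t}\,dr .
\end{equation}
Since $L$ is skew-adjoint and $K$ is an orthogonal projection on $L^2(\rho)$,
$$\|f_t\|^2+2\int_0^t\|(1-K)f_r\|^2dr=\|f_0\|^2 .$$
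The map $t\mapsto f_t$ is uniformly continuous, because $\|f_{t+h}-f_t\|\leq\|f_h-f_0\|$. It follows that $\|(1-K)f_t\|\to0$.

Let $g$ be a weak limit of $f_{t_j}$ with $t_j\to\infty$. By \eqref{duh}, for each $h\in\R$ the function $g\circ\Phi_{-h}$ is the weak limit of $f_{t_j+h}$. It is therefore fixed by $K$, and $g\in\cG$. By Proposition~\ref{p:rig}, $g$ is constant, so $g=1$. Thus $f_t\rightharpoonup1$ in $L^2(\rho)$.
\end{proof}

\section{Entropy production for smooth data}\label{s:ent}
From now on the assumptions of Theorem~\ref{thm3} are in force. By approximation in total variation, we may assume that the initial law has a bounded density with respect to $\mu_s$ and is carried by $\{M\leq m_0\}$, with $m_0<m$.

Let $\nu_t$ be the law at time $t$ of the truncated process on $E_J$. Its generator is $\mathcal L=L_J+K-1$. For large $T$, set
$$
\nu_{T,J}=\frac1T\int_0^T\nu_t\,dt,\qquad N=T^{\frac1{\alpha-4}},\qquad W=N^3,\qquad\eps=(W/T)^{1/2}.
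$$
Constants may depend on $\alpha$, $s$, $m$ and the initial law. They never depend on $T$, on $J$, or on the frequency $n$ of Section~\ref{s:tight}. Suprema are taken over $E_J\cap\{M<m\}$.

\begin{proposition}\label{p:ent}
The measure $\nu=\nu_{T,J}$ satisfies $\nu(\cE)\lesssim W$. For $f$ bounded and measurable, and for $\psi\in C^1(E_J)$,
\begin{gather}
|\nu(Kf-f)|\lesssim\eps\sup|f|,\label{P2}\\
|\nu(L_J\psi)|\lesssim\eps\sup|\psi|,\qquad|\nu(\psi\circ\Phi^J_t-\psi)|\lesssim\eps|t|\sup|\psi|.\label{P3}
\end{gather}
\end{proposition}
\begin{proof}
$\bullet$ \textbf{Step 1: The high frequencies remain cold.} Take
$$a(p)=\min\big(\jb p^{2s},\ \max(1,p/N)^{4s}\big).$$
Both $a$ and $\tilde a$ are admissible, and $a(p)=p^{2s}$ for $p\geq N^2$. The functions $F=Q_{\tilde a}-M+m$ and $Q_a-M$ do not depend on $(u_0,u_1)$, so the jumps do not change them. Also $F\geq Q_{\tilde a}$. Since $N^{4-\alpha}=T^{-1}$, Lemma~\ref{l:energy} gives
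$$
|Z_a|+|Z_{\tilde a}|+|\mathcal L(F+Z_{\tilde a})|+|\mathcal L(Q_a-M+Z_a)|\lesssim T^{-1}F .
$$
Initially, $\nu_0(F)\lesssim1+\sum\max(1,|n|/N)^{-2}\lesssim N$. Gronwall's lemma applied to $F+Z_{\tilde a}$ yields $\nu_t(F)\lesssim N$ for $t\leq T$. Therefore
\begin{equation}\label{cold}
\nu_t(Q_a)-\nu_0(Q_a)\leq CN\qquad(0\leq t\leq T).
\end{equation}

\noindent$\bullet$ \textbf{Step 2: The entropy balance.} Let $p_t$ be the Lebesgue density of $\nu_t$, and let
$$h(t)=\int p_t\log p_t+\nu_t(\cE)$$
be its entropy relative to the finite measure $e^{-\cE}du$. This measure is preserved by $\Phi^J_t$ and by $K$, so $h$ is nonincreasing and bounded below. Let $d(t)$ be the entropy of $\nu_t$ relative to $\nu_tK$. By the chain rule for entropy, the entropy of $\nu_tK$ relative to $e^{-\cE}du$ is $h(t)-d(t)$. Conditioning on the last ring gives
$$\nu_t=e^{-t}(\Phi^J_t)_*\nu_0+\int_0^te^{r-t}(\Phi^J_{t-r})_*(\nu_rK)\,dr .$$
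By convexity,
$$h(t)\leq G(t):=e^{-t}h(0)+\int_0^te^{r-t}(h(r)-d(r))\,dr.$$
Since $G'=h-G-d\leq-d$, we obtain $\int_0^td(r)\,dr\leq h(0)-h(t)$.

The density of $\nu_0$ with respect to the projection of $\mu_s$ is bounded uniformly in $J$. Moreover $\nu_0(\cE)\lesssim1$, because $s>\frac{\alpha+1}2$ and $m_0<m$. Hence
$$h(0)\leq C+\sum_{|n|\leq J}\Big(\log\frac{\jb n^{2s}}\pi-\jb n^{2s}\nu_0(I_n)\Big).$$
On the other hand, the entropy of $\nu_t$ relative to the Gaussian probability measure proportional to $e^{-Q_a}du$ is nonnegative. This gives
$$h(t)\geq\nu_t(\cE)+\sum_{|n|\leq J}\log\frac{a(|n|)}\pi-\nu_t(Q_a).$$
We subtract these two bounds, and use \eqref{cold} and the inequality $a(|n|)\leq\jb n^{2s}$, which is an equality for $|n|\geq N^2$. For $t\leq T$ we get
\begin{equation}\label{balance}
\int_0^td(r)\,dr+\nu_t(\cE)\lesssim N+N^2\log N\lesssim W .
\end{equation}

\noindent$\bullet$ \textbf{Step 3: Averaging in time.} The bound on $\nu(\cE)$ follows from \eqref{balance}. So does \eqref{P2}, by the inequalities of Pinsker and Cauchy--Schwarz. Next, $\nu(\mathcal L\psi)=T^{-1}(\nu_T(\psi)-\nu_0(\psi))$, which gives the first bound in \eqref{P3}. To get the second one, apply the first to $\psi\circ\Phi^J_r$ and integrate in $r$.
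\end{proof}

\section{Uniform bounds on the high frequencies}\label{s:tight}
The bound $\nu(\cE)\lesssim W$ controls only the frequencies which are larger than a power of $T$. The aim of this section is to control all of them.

\begin{proposition}\label{p:tight}
We have $\nu_{T,J}(\|u\|_{\alpha/3}^2)\lesssim1$, uniformly in $J$ and in large $T$.
\end{proposition}

We work on $E_J$, and we write $\nu$, $L$, $\Phi_t$ for $\nu_{T,J}$, $L_J$, $\Phi^J_t$. Fix a smooth function $\chi:\R_+\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$R=W^4,\qquad\chi_R=\chi(\cE/R).$$
The assumption $\alpha\geq400$ ensures that
\begin{equation}\label{num}
\eps W^{61}=T^{-\frac12+\frac{369}{2(\alpha-4)}}\longrightarrow0 .
\end{equation}

\subsection{An approximate integration by parts}
For a smooth function $F$ on $E_J$, let $[F]$ be the supremum over $\{\cE\leq2R\}$ of the derivatives of order at most two of $F$ and of $LF$. Derivatives are measured with respect to the $H^1$ norm.

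\begin{lemme}\label{l:kms}
Let $\psi=\chi_R^2F$. For $|t|\leq1$,
$$|\nu\big((D^\dagger\psi)\circ\Phi_t\big)|\lesssim\eps R^{10}[F].$$
\end{lemma}
\begin{proof}
Let $A=\p_1$ and $B=\bp_0$. Since $L\cE=0$, Lemma~\ref{l:comm} gives
$$
2iD^\dagger\psi=A^\dagger B^\dagger L\psi-A^\dagger LB^\dagger\psi-B^\dagger LA^\dagger\psi+LB^\dagger A^\dagger\psi .
$$
By \eqref{ibp}, $K$ annihilates the first three terms, so \eqref{P2} applies to them. The first bound in \eqref{P3} applies to the last term, and the second one removes $\Phi_t$. It is thus enough to bound by $CR^{10}[F]$ the suprema of the first three terms, of $B^\dagger A^\dagger\psi$ and of $D^\dagger\psi$.

On $\{\cE\leq2R\}$ we have $\|u\|_{\alpha/2}^2\leq2R$, $U'\lesssim R^2$ and $U''\lesssim R^3$. From the formula for $\bp_n\cE$ we find
$$
|B\cE|+|D\cE|\lesssim R^2,\qquad|AB\cE|\lesssim R^3,\qquad|LB\cE|\lesssim R^4,\qquad|ALB\cE|\lesssim R^5 .
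$$
Here the factors $\lambda_n$ produced by $L$ are absorbed by $\|u\|^2_{\alpha/2}$, since the two largest frequencies in each term are comparable or bounded. Finally $LBF=BLF-[B,L]F$, and the quadratic field $[B,L]$ and its derivative are $O(R)$ in $H^1$. The same bounds hold with $A$ and $B$ exchanged. We conclude by the Leibniz rule.
\end{proof}

\subsection{Estimate of a single mode}
\begin{lemma}\label{l:mode}
There is a constant $n_0$ such that, for $n_0\leq n\leq\min(J-1,W^{3/\alpha})$,
$$
\nu(I_{n+1}+I_{-n-1})\lesssim n^{12-\alpha}+\eps W^{58}+W^{-3}+\nu(\|u\|_1>n^2).
$$
\end{lemma}
\begin{proof}
It suffices to treat $I_{n+1}$. Indeed, after the reflection $x\mapsto-x$ the bath acts on the modes $0$ and $-1$, and Lemma~\ref{l:kms} remains true with $A=\p_0$ and $B=\bp_{-1}$. Set
$$\Delta_k=\lambda_{k+1}-\lambda_k,\qquad w_k=u_k\bar u_{k+1},\qquad\tau=n^{3-\alpha},\qquad\delta=n^{12-\alpha}.$$

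\noindent$\bullet$ \textbf{Step 1: Isolating two modes.} Fix $\eta\in C_c^\infty((-1,1))$ with $\int\eta=1$, and let $\zeta(t)=\tau^{-1}\eta(t/\tau)e^{i\Delta_nt}$. Then $\|\zeta^{(j)}\|_{L^1}\lesssim\Delta_n^j$ for $j=0,1,2$. Define a vector field $X$ and a function $z$ by
$$
X\varphi=\int\zeta(t)\,\big(D(\varphi\circ\Phi_{-t})\big)\circ\Phi_t\,dt,\qquad
z=-\frac i{\Delta_n}\int\zeta'(t)\,Y\circ\Phi_t\,dt .
$$
Since $\cE$ is conserved and $D\cE=iLY$, we have the exact identity
\begin{equation}\label{XE}
X\cE=\Delta_nz .
\end{equation}

If $\Phi_t$ were the linear flow, we would have $X=\sum c_kD_k$ and $z=\sum c_k\Delta_k\Delta_n^{-1}w_k$, with $c_k=\widehat\eta(\tau(\Delta_k-\Delta_n))$. Here $c_n=1$. For $k\neq n$ we have $\tau|\Delta_k-\Delta_n|\gtrsim n$, so the rapid decay of $\widehat\eta$ gives $(1+|\Delta_k|/\Delta_n)|c_k|\lesssim n^{-\alpha}$.

Let $n$ be large, $\|u\|_1\leq4n^2$ and $|t|\leq\tau$. By Duhamel's formula in the algebra $H^1$, the map $\Phi_t$ differs from the linear flow by $O(\tau n^6)$, and so do its first two derivatives. Therefore, on $\{\|u\|_1\leq2n^2,\ M<m\}$, the field $X-D_n$ is $O(n^{11-\alpha})$ in $H^1$, and $z-w_n$ and its derivative are $O(n^{11-\alpha})$. The field $D_n$ is $O(n)$ in $H^1$. On this set we obtain
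\begin{equation}\label{approx}
\|X-D_n\|_{H^1}+|z-w_n|+|X\bar z-D_n\bar w_n|\lesssim\delta .
\end{equation}

\noindent$\bullet$ \textbf{Step 2: Positivity.} Let $S=I_n+I_{n+1}+\delta$, and let $g$ be either $1/S$ or $I_{n+1}/S$. Set
$$\theta=\chi_R\,\chi(n^{-4}\|u\|_1^2),\qquad F=\chi(n^{-4}\|u\|_1^2)^2g\bar z .$$
We claim that $[F\circ\Phi_{-t}]\lesssim n^{6\alpha}$ for $|t|\leq\tau$. Indeed, $L$ commutes with $\Phi_{-t}$. The functions $LI_n$, $LI_{n+1}$ and $L\|u\|_1^2$ are bounded quartic forms on $H^1$, and $Lz=i\Delta_n^{-1}\int\zeta''(t)\,Y\circ\Phi_t\,dt$. The derivatives of $g$ of order at most three are $O(\delta^{-4})$. This gives the bound $\delta^{-4}\Delta_nn^{40}\lesssim n^{6\alpha}$.

We apply Lemma~\ref{l:kms} to $F\circ\Phi_{-t}$ and integrate against $\zeta$. By \eqref{XE},
$$
\big|\nu\big(X(\theta^2g\bar z)\big)-\Delta_n\nu(\theta^2g|z|^2)\big|\lesssim\eps R^{10}n^{6\alpha}\leq\eps W^{58}=:e .
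$$
Since $\Delta_n\lesssim R$, \eqref{XE} and \eqref{approx} show that $|X\theta|\lesssim1$. Hence $2\theta g|z||X\theta|\leq\frac12\Delta_n\theta^2g|z|^2+Cg/\Delta_n$, and
\begin{equation}\label{pos}
\tfrac12\Delta_n\nu(\theta^2g|z|^2)\leq\mathrm{Re}\,\nu\big(\theta^2X(g\bar z)\big)+C\Delta_n^{-1}\sup g+Ce .
\end{equation}

\noindent$\bullet$ \textbf{Step 3: The two choices of $g$.} We have
$$D_nI_{n+1}=w_n,\qquad D_nS=0,\qquad D_n\bar w_n=I_n-I_{n+1}.$$
On the support of $\theta$, \eqref{approx} gives $|z|\lesssim S$, and $|(X-D_n)I_k|\lesssim\delta S^{1/2}$ for $k=n,n+1$.

For $g=1/S$, it follows that $|X(g\bar z)|\lesssim1$. Since $\delta\Delta_n\geq1$, \eqref{pos} yields $\nu(\theta^2|z|^2/S)\lesssim\delta+e$. As $I_nI_{n+1}=|w_n|^2\lesssim|z|^2+\delta^2$, we get
\begin{equation}\label{first}
\nu(\theta^2I_nI_{n+1}/S)\lesssim\delta+e .
\end{equation}
For $g=I_{n+1}/S$, the same bounds give
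$$X(g\bar z)=\frac{2I_nI_{n+1}-I_{n+1}^2}S+O(\delta).$$
The left-hand side of \eqref{pos} is nonnegative, so \eqref{first} implies $\nu(\theta^2I_{n+1}^2/S)\lesssim\delta+e$. Now $I_{n+1}\leq(I_nI_{n+1}+I_{n+1}^2)/S+\delta$, and thus $\nu(\theta^2I_{n+1})\lesssim\delta+e$.

To remove $\theta$, use $I_{n+1}\leq m$ and $\nu(\cE>R)\lesssim W/R=W^{-3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tight}]
Let $\beta=\alpha/3$ and $Q=\nu(\|u\|_\beta^2)$. This number is finite, because $J$ is finite and $M<m$. By interpolation, $\|u\|_1\lesssim\|u\|_\beta^{1/\beta}$, so that
$$\nu(\|u\|_1>n^2)\lesssim n^{-4\beta}Q.$$
The frequencies $|n|>W^{3/\alpha}$ contribute at most $W^{-1}\nu(\cE)\lesssim1$ to $Q$. We also have $\sum_{1\leq n\leq W^{3/\alpha}}n^{2\beta}\leq W^3$. For every $n_1\geq n_0$, Lemma~\ref{l:mode} therefore gives
$$
Q\leq C\Big(n_1^{2\beta}+\eps W^{61}+\sum_{n\geq n_1}n^{12-\alpha/3}\Big)+CQ\sum_{n\geq n_1}n^{-2\beta}.
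$$
We choose $n_1$ so large that the last term is at most $Q/2$, and we use \eqref{num}.
\end{proof}

\section{Convergence to the Gibbs measure}\label{s:end}
It suffices to prove Theorem~\ref{thm3} for $\frac\alpha4<\sigma<\frac\alpha3$. Let $\bar\nu_T$ be the average over $[0,T]$ of the law of $u(t)$.

\subsection{Convergence of the averaged laws}
\begin{proposition}\label{p:conv}
As $T\to\infty$, $\bar\nu_T$ converges weakly to $\rho$ on $H^\sigma$. Moreover, $\rho$ is invariant under $\Phi_t$.
\end{proposition}
\begin{proof}
Choose $J(T)\to\infty$ such that the Prokhorov distance on $H^\sigma$ between $\bar\nu_T$ and $\nu^T:=\nu_{T,J(T)}$ is at most $1/T$. By Proposition~\ref{p:tight}, the family $(\nu^T)$ is tight. Let $\nu$ be a limit point. It is carried by $\{M\leq m\}$. It is invariant under $\Phi_t$, by \eqref{P3} and the convergence of the truncated flows.

Let $\nu_*$ be the restriction of $\nu$ to $\{M=m\}$, where the bath is ineffective. This measure is also invariant. We first show that it vanishes. By interpolation, every fixed power $\|u\|_1^p$ with $p\leq10$ is uniformly integrable with respect to $(\nu^T)$.

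\smallskip\noindent
$\bullet$ \textbf{Step 1: The mode $0$ vanishes $\nu_*$-almost everywhere.} By \eqref{ibp}, $K(u_0\p_0\cE)=1$. Hence $K(U'(M)I_0)\lesssim1+\|u\|_1^3$. For $A>0$, \eqref{P2} then gives
$$\nu^T\big(\min(U'(M)I_0,A)\big)\leq C+C\eps A.$$
Extend this function to $\{M=m\}$ by $A\mathbf 1_{I_0>0}$. The extension is lower semicontinuous, so $A\nu_*(I_0>0)\leq C$. We let $A\to\infty$.

\smallskip\noindent
$\bullet$ \textbf{Step 2: All the modes vanish $\nu_*$-almost everywhere.} Fix $k$ and a smooth function $\phi$, and let $F=\phi(M)\bar u_ku_{k+1}$. Then $[F]\lesssim R^2$. Since $D\cE=iL_JY$,
$$
D^\dagger(\chi_R^2F)=\chi_R^2\,(DF+iY\,L_JF)+F\,D(\chi_R^2)-iL_J(\chi_R^2FY).
$$
We integrate against $\nu^T$. The left-hand side tends to zero by Lemma~\ref{l:kms} and \eqref{num}, and the last term tends to zero by \eqref{P3}. The term $FD(\chi_R^2)$ contributes $O(W/R)$, because $|D\cE|\lesssim\cE+\|u\|_1^4$. Moreover $\nu^T(\cE>R)\to0$ and $|L_JF|\lesssim1+\|u\|_1^3$.

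In the limit we get $\nu(DF+iY\,LF)=0$, where now $Y=\sum_{j\in\Z}u_j\bar u_{j+1}$. Let $\phi$ decrease to the indicator function of $\{m\}$. This gives
$$
\nu_*\big(I_k-I_{k+1}+iY\,L(\bar u_ku_{k+1})\big)=0 .
$$

Suppose that one of $u_k$, $u_{k+1}$ vanishes $\nu_*$-almost everywhere. By invariance, it vanishes identically along almost every trajectory, so $L(\bar u_ku_{k+1})=0$. The last identity then shows that the other one vanishes too. Starting from Step 1, we find that $u=0$ almost everywhere for $\nu_*$. Since $m>0$, this means that $\nu_*=0$.

\smallskip\noindent
$\bullet$ \textbf{Step 3: Identification.} Let $f$ be bounded and continuous. Then $Kf$ is continuous on $\{M<m\}$, which has full $\nu$ measure. So \eqref{P2} passes to the limit, and $\nu K=\nu$. By Theorem~\ref{thm1}, $\nu=\rho$.
\end{proof}

\subsection{Convergence of the time averages}
\begin{proof}[Proof of Theorem~\ref{thm3}]
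The process with initial law $\rho$ is stationary. Let us check that it is ergodic. If $A$ is an invariant set, the $L^2$ identity of Section~\ref{s:mix} shows that $K\mathbf 1_A=\mathbf 1_A$. By \eqref{duh}, $A$ is then invariant under $\Phi_t$. If $\rho(A)>0$, Theorem~\ref{thm1} applies to $\rho(\cdot\,|A)$, and so $\rho(A)=1$.

For $\ell>0$, set
$$F_\ell(v)=\mathbb E\Big[\,\Big|\frac1\ell\int_0^\ell f(u(t))\,dt-\rho(f)\Big|\ \Big|\ u(0)=v\Big].$$
This function is bounded and continuous on $H^\sigma\cap\{M<m\}$. By the Markov property,
$$
\mathbb E\,\Big|\frac1T\int_0^Tf(u(t))\,dt-\rho(f)\Big|\leq\bar\nu_T(F_\ell)+\frac{2\ell}T\sup|f| .
$$
By Proposition~\ref{p:conv}, the right-hand side tends to $\rho(F_\ell)$ as $T\to\infty$. By the ergodic theorem, $\rho(F_\ell)\to0$ as $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (1), apply Theorem~\ref{thm3} to $f=\min(I_n,m)$. Since $|g_n|^2-1$ tends weakly to zero in $L^2(\mu)$ and $d\rho/d\mu$ is bounded, $(1+\lambda_n)\rho(I_n)\to1$. For (2), the set $\{\|u\|_{(\alpha-1)/2}\leq A\}$ is closed in $H^\sigma$ and has $\rho$ measure zero. We apply Theorem~\ref{thm3} to continuous functions which decrease to its indicator function.
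\end{proof}

\end{document}
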